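# A polyhedral criterion for finite generation of log canonical places

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v$ be a log canonical place of a $\mathbb Q$-complement of a klt pair $(\operatorname{Spec}R,\Delta)$. We prove that $\operatorname{gr}_vR$ is finitely generated if and only if a certain closed cone of tangent vectors at $v$ is rational polyhedral. For generic $v$, this says that the closed cone spanned by the value semigroup is rational polyhedral. We also prove the finiteness conjecture of Liu and Xu on Kollár valuations, in its strong form.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic zero. Throughout, $X=\operatorname{Spec}R$ is an affine variety of dimension $n$ and $(X,\Delta)$ is klt. We fix a $\mathbb Q$-*complement* $D$, that is, an effective $\mathbb Q$-Cartier $\mathbb Q$-divisor such that $(X,\Delta+D)$ is lc.

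Write $A=A_{X,\Delta}$ for the log discrepancy. Let $\mathrm{LC}$ be the set of lc places of $(X,\Delta+D)$: the valuations $w$ on $X$ with $A(w)=w(D)$, including the trivial valuation $0$. The lc places of a pair $(X,\Delta+\mathfrak a^c)$ as in [Xu21] arise by forming $D$ from general members of $\mathfrak a$.

### Previous results

Xu [Xu21, Theorems 1.3 and 1.4] attached to divisorial lc places $E_1,\dots,E_r$ a degeneration of $X$ over $\mathbb A^r$. He showed that $\operatorname{gr}_vR$ is finitely generated if and only if the central fibre is irreducible for suitable $E_i$. He left open how to detect this irreducibility. Finite generation can fail [AZ22], [LXZ22, §6]. The best later results known to me are the following.

* Liu–Xu–Zhuang [LXZ22] and Xu–Zhuang [XZ25, Theorem 4.1] characterized the valuations for which $\operatorname{gr}_vR$ is finitely generated *and the degeneration is klt*. These are the Kollár, or special, valuations. This settled the two conjectures in [Xu21].
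* Chen [Che25, Theorem 1.1] gave a more general sufficient condition, using log canonical Fano models.
* For affine log Calabi–Yau varieties, Liu [Liu26] showed that finite generation is independent of the compactification. He also showed that a finitely generated valuation is special exactly when it is maximal for a natural order. See [Liu26, §1] also for Peng's work on del Pezzo surfaces.

The finite generation problem for general lc places is posed in [LX24, Questions 1.1 and 1.2].

### New results

Choose a projective log resolution $Y$ of $(X,\Delta+D)$. Let $S_j$, $j\in J$, be the prime divisors on $Y$ that are lc places. After further blow-ups, every nonempty intersection of the $S_j$ is connected. The map $w\mapsto(w(S_j))_j$ then identifies $\mathrm{LC}$ with a union of faces of $\mathbb R^J_{\ge0}$.

For $v\in\mathrm{LC}$ and $0\ne f\in R$, put
$$T_v=\{\xi\in\mathbb R^J: v+s\xi\in \mathrm{LC}\text{ for }0<s\ll1\},\qquad \partial_\xi f=\frac{d}{ds}\Big|_{s=0^+}(v+s\xi)(f),$$
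$$C_v=\{\xi\in T_v:\ \partial_\xi f\ge0\text{ for all }0\ne f\in R\}.$$
Thus $C_v$ is the closed cone of directions in which no regular function loses order of vanishing, to first order.

**Theorem A.** *Let $0\neq v\in\mathrm{LC}$, with any centre and any rational rank. The following are equivalent.*

1. *$\operatorname{gr}_vR$ is a finitely generated $k$-algebra.*
2. *$C_v$ is a finite union of rational polyhedral cones.*
3. *There is $\varepsilon>0$ such that every $\xi\in T_v\cap\mathbb Z^J$ with $A(\xi)=0$ and $\xi+\varepsilon v\in C_v$ lies in $C_v$.*

Here $A$ is extended linearly to $\mathbb R^J$.

Call $v$ *generic* if it lies in the interior of a maximal face $\mathbb R^r_{\geq 0}$ of $\mathrm{LC}$ and its $r$ coordinates are linearly independent over $\mathbb Q$. This excludes only countably many hyperplanes in each maximal face. For generic $v$, there is a unique $\operatorname{wt}(f)\in\mathbb N^r$ with $v(f)=\langle v,\operatorname{wt}(f)\rangle$.

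**Corollary B.** *For generic $v\in\mathrm{LC}$, the following are equivalent.*

1. *$\operatorname{gr}_vR$ is finitely generated.*
2. *The value semigroup $v(R\setminus0)$ is finitely generated.*
3. *The closed convex cone spanned by $\operatorname{wt}(R\setminus 0)$ is rational polyhedral.*

We do not assume $r=n$, so the graded pieces of $\operatorname{gr}_vR$ can have unbounded dimension. Also, (3) concerns only the *closure* of the cone.

**Corollary C.** *Let $(\bar X,\bar\Delta)$ be a klt log Fano pair, let $L=-l(K_{\bar X}+\bar\Delta)$ be ample and Cartier, and let $R=\bigoplus_m H^0(mL)$. Let $v$ be an lc place of a $\mathbb Q$-complement of $(\bar X,\bar\Delta)$. Define $T_v$ and $\partial_\xi$ as above, on $\bar X$. Then $\operatorname{gr}_vR$ is finitely generated if and only if*
$$\lambda_v(\xi)=\inf\{\partial_\xi f/m:\ m>0,\ 0\ne f\in H^0(mL)\}$$
*is rational piecewise linear on $T_v$, with finitely many pieces. For generic $v$, this holds if and only if the Newton–Okounkov body $\overline{\{\operatorname{wt}(f)/m\}}\subset\mathbb R^r$ is a rational polytope.*

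Now fix a closed point $o\in X$. Following [LX24], a *Kollár model* is a projective birational morphism $\mu\colon W\to X$ with exceptional locus a reduced divisor $E$, together with a boundary $\Gamma\ge\mu_*^{-1}\Delta$, such that $(W,E+\Gamma)$ is qdlt, $\lfloor E+\Gamma\rfloor=E$, and $-(K_W+E+\Gamma)$ is $\mu$-ample. A valuation centred at $o$ is *Kollár* if it lies in $\mathrm{QM}(W,E)$ for such a model over a neighbourhood of $o$.

**Theorem D.** *Let $P\subset \mathrm{LC}$ be a finite union of rational polyhedral cones whose nonzero points are Kollár valuations centred at $o$. Then $P$ is the support of a finite rational simplicial fan, each of whose nonzero cones is $\mathrm{QM}(W,E)$ for a Kollár model. The algebras $\operatorname{gr}_vR$, for $v\in P\setminus0$, fall into finitely many isomorphism classes.*

This proves the finiteness statements (2) and (2′) of [LX24, Conjecture 1.8]. Liu and Xu proved them when the dual complex has dimension one. The other parts of that conjecture, (1) and (1′), were disproved in [Liu26].

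**Method.** The new observation behind Theorem A is that a node of Xu's central fibre, where two components meet, produces an *integral* vector outside $C_v$. Diophantine approximation, used for quasi-monomial valuations in [LiX18], makes this vector arbitrarily close to $C_v$. That is impossible when $C_v$ is rational polyhedral.

Theorem D rests on Proposition 6.3. Its proof is in the spirit of the minimal model program (MMP) proof of invariance of log plurigenera in [HMX13].

## 2. Preliminaries

We use the following standard facts about monomial valuations; see [JM12] and [BL26, Lemma 2.3].

**(P1)** For $0\ne f\in R$ and a face $\tau$ of $\mathrm{LC}$, there is a finite set $M\subset\mathbb N^J$ with $w(f)=\min_{m\in M}\langle w,m\rangle$ on $\tau$. So $w(f)$ is concave on $\tau$ and nondecreasing in each coordinate.

**(P2)** $A|_{\mathrm{LC}}$ is the restriction of a linear form with positive rational coefficients.

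**(P3)** Each coordinate $w(S_j)$ equals $w(\mathfrak b_j)-w(\mathfrak c_j)$ for some nonzero ideals of $R$. Indeed, $S_j$ is a difference of globally generated divisors on $Y$.

**(P4)** The rational rank of $v$ is the dimension of the smallest rational subspace $N_v\subset\mathbb R^J$ containing $v$. The primitive integral points of $\mathrm{LC}$ are the valuations $\operatorname{ord}_E$ of the divisorial lc places.

**(P5)** A valuation centred at the closed point of a regular local ring is monomial in a regular system of parameters if its values on them are $\mathbb Q$-linearly independent.

We have $T_v=\bigcup_{\tau\ni v}(\tau+\mathbb Rv)$. On $\tau+\mathbb Rv$,
$$\partial_\xi f=\min\{\langle\xi,m\rangle: m\in M,\ \langle v,m\rangle=v(f)\}.$$
Two integral linear forms that agree at $v$ agree on $N_v$. Hence $T_v+N_v=T_v$, and
$$\partial_{\xi+\zeta}f=\partial_\xi f+\partial_\zeta f\quad(\zeta\in N_v),\qquad w(f)=\partial_wf\quad(w\in\mathrm{LC}\text{ near }v).\tag{2.1}$$
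The neighbourhood in the second formula depends on $f$. In particular, $\partial_vf=v(f)$, and $w(f)$ is linear near $v$ in $N_v$. We write $\partial^v_\xi$ when the base point must be specified.

From [BCHM10] we use two facts.

* Finitely many exceptional divisors of log discrepancy at most $1$ over a klt pair can be extracted on a $\mathbb Q$-factorial model with no other exceptional divisors. This model is of Fano type over the base.
* On a $\mathbb Q$-factorial variety of Fano type over a base, multisection rings are finitely generated, every $\mathbb Q$-divisor has a terminating MMP, and nef $\mathbb Q$-divisors are semiample.

## 3. Xu's degeneration

Let $e_i=\operatorname{ord}_{E_i}\in\mathrm{LC}$, for $1\le i\le r$, be distinct and have the same centre on $X$. Put $\mathbf e(f)=(e_1(f),\dots,e_r(f))$ and
$$\mathfrak a_m=\{f:\mathbf e(f)\ge m\},\qquad \mathcal R=\bigoplus_{m\in\mathbb Z^r}\mathfrak a_mt^{-m},\qquad \tilde f=ft^{-\mathbf e(f)}\in\mathcal R.$$
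Let $\mathcal X=\operatorname{Spec}\mathcal R$, $\mathcal H=\operatorname{div}(t_1\cdots t_r)$, and $X_0=(t_1=\dots=t_r=0)$. Any homogeneous element of $\mathcal R$ with nonzero restriction to $X_0$ is of the form $\tilde f$.

For $w\in\mathrm{LC}$ and $a\in\mathbb R^r_{\ge0}$, define
$$[w,a]\Big(\sum f_mt^m\Big)=\min_m\big(w(f_m)+\langle a,m\rangle\big).$$
Let $H$ be the coordinate divisor of $\mathbb A^r$. The log resolution $Y\times\mathbb A^r$ shows that the $[w,a]$ are exactly the lc places of $(X\times\mathbb A^r,\Delta+D+H)$. The valuation $[w,a]$ is nonnegative on $\mathcal R$ if and only if $w(f)\ge\langle a,\mathbf e(f)\rangle$ for all $f$.

When the centre is a closed point, the next lemma is essentially [Xu21, Theorem 3.5 and Proposition 3.6]. We include a proof.

**Lemma 3.1.** *$\mathcal X$ is a normal variety. Let $\mathcal B$ be the closure of $(\Delta+D)\times\mathbb G_m^r$. Then the birational morphism*
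$$(\mathcal X,\mathcal B+\mathcal H)\to(X\times\mathbb A^r,\Delta+D+H)$$
*is crepant. The scheme $X_0$ is nonempty, connected, reduced, Cohen–Macaulay of pure dimension $n$, and at worst nodal in codimension one.*

*Proof.* Extract the $E_i$ using the klt pair $(X,\Delta+(1-\varepsilon)D)$. This shows that $\bigoplus_{m\in\mathbb N^r}\mathfrak a_mt^{-m}$ is finitely generated. Together with the $t_i$, it generates $\mathcal R$.

Let $1_i$ be the $i$-th standard basis vector. The ring $\mathcal R$ is the intersection of $R[t_1^{\pm1},\dots,t_r^{\pm 1}]$ with the valuation rings of the $[e_i,1_i]$. So it is normal, and every prime divisor in $\mathcal H$ has one of these valuations. These are lc places, and $[e_i,1_i](t_j)=\delta_{ij}$. Since $\mathcal X\setminus\mathcal H=X\times\mathbb G_m^r$, crepancy follows.

For small $\varepsilon>0$, the crepant pullback of the klt boundary $\Delta+(1-\varepsilon)(D+H)$ is effective. Hence $\mathcal X$ is Cohen–Macaulay.

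Now cut successively by $t_1,\dots,t_r$ and apply adjunction [Kol13, Chapter 4]. At each step we have a Cohen–Macaulay slc pair whose boundary contains the divisors of the remaining $t_i$. The next cut is a reduced Cartier divisor, so it is again Cohen–Macaulay and carries such a pair. Thus $X_0$ is Cohen–Macaulay and demi-normal of pure dimension $n$.

Finally, $\mathcal O(X_0)$ is $\mathbb N^r$-graded. Its degree-zero part is the coordinate ring of the common centre, which is a domain. So $X_0$ is nonempty and connected. ∎

**Lemma 3.2.** *Let $\nu$ be a valuation centred at a point $p\in\mathcal X$ where $K_{\mathcal X}$ is Cartier. Suppose $\nu$ is an lc place of $(\mathcal X,\mathcal H)$. Then $\nu=[w,a]$, where $a_i=\nu(t_i)$, $w\in\mathrm{LC}$, and $A(w)=\sum a_iA(e_i)$.*

*Proof.* Since $(\mathcal X,\mathcal B+\mathcal H)$ is lc, we have $p\notin\operatorname{Supp}\mathcal B$, and $\nu$ is an lc place of this pair. By crepancy, $\nu=[w,a]$. Near $p$, the pullback of $D$ is $\sum e_i(D)\operatorname{div}(t_i)$. Hence $A(w)=w(D)=\sum a_iA(e_i)$. ∎

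Let $V$ be an irreducible component of $X_0$. The local ring $\mathcal O_{\mathcal X,V}$ is regular, with parameters $t_1,\dots,t_r$. By Lemma 3.2, its monomial valuation of weight $a\in\mathbb R^r_{\ge0}$ is $[u_V(a),a]$ for some $u_V(a)\in\mathrm{LC}$. The function $a\mapsto u_V(a)(f)$ is concave and piecewise linear, and
$$A(u_V(a))=\sum a_iA(e_i),\qquad u_V(a)(f)=\langle a,\mathbf e(f)\rangle\quad\text{if }\tilde f|_V\ne0.\tag{3.1}$$

**Lemma 3.3.** *Suppose $X_0$ is irreducible. Let $v=u_{X_0}(a)$ with $a\in\mathbb R^r_{>0}$.*

1. *$\operatorname{gr}_vR\cong\mathcal O(X_0)$.*
2. *There is a finite set $\mathcal F\subset R\setminus0$, independent of $a$, such that any $w\in\mathrm{LC}$ with $w\ge v$ on $\mathcal F$ satisfies $w\ge v$ on $R$.*

*Proof.* We have $v(\mathfrak a_m)\ge\langle a,m\rangle$. This gives an algebra map
$$\mathcal O(X_0)=\bigoplus_{m\in\mathbb N^r}\mathfrak a_m\Big/\sum_i\mathfrak a_{m+1_i}\longrightarrow\operatorname{gr}_vR.$$
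Consider a finite sum $f=\sum_{\langle a,m\rangle\ge\lambda}f_m$ with $f_m\in\mathfrak a_m$. Suppose some $f_m$ with $\langle a,m\rangle=\lambda$ has nonzero class in $\mathcal O(X_0)$. Then $f_mt^{-m}$ is a unit at the generic point of $X_0$. Writing $f=\sum t^m(f_mt^{-m})$, the definition of a monomial valuation gives $v(f)=\lambda$. So the map is injective.

For $f\ne0$, there is a largest $\lambda$ with $f\in\sum_{\langle a,m\rangle\ge\lambda}\mathfrak a_m$, because $\langle a,\mathbb N^r\rangle$ is discrete and $\lambda\le v(f)$. The preceding computation applies to this $\lambda$. So the map is surjective, and
$$\{f:v(f)\ge\lambda\}=\sum_{\langle a,m\rangle\ge\lambda}\mathfrak a_m.\tag{3.2}$$

For (2), choose $\mathcal F$ so that the $\tilde f$, for $f\in\mathcal F$, generate $\mathcal R$ over $k[t_1,\dots,t_r]$. If $w\ge v$ on $\mathcal F$, then $[w,a]\ge0$ on these generators, and hence on $\mathcal R$. Thus $w(\mathfrak a_m)\ge\langle a,m\rangle$, and (3.2) gives $w\ge v$. ∎

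## 4. A node gives an integral tangent vector

**Proposition 4.1.** *Suppose $X_0$ is reducible. Let $V$ be a component, let $a\in\mathbb R_{>0}^r$ have $\mathbb Q$-linearly independent entries, and put $v=u_V(a)$. Then there is $\xi\in T_v\cap\mathbb Z^J$ such that $A(\xi)=0$, $\xi\notin C_v$, and*
$$\partial_\xi f\ \ge\ -\frac{v(f)-\langle a,\mathbf e(f)\rangle}{\min_i a_i}\qquad\text{for all }0\ne f\in R.\tag{4.1}$$

*Proof.* **Step 1: the node.** A connected Cohen–Macaulay scheme is connected in codimension one [Har62]. So $V$ meets another component at a codimension-one point $p$ of $X_0$, and $p$ is a node.

Let $\mathcal O=\mathcal O_{\mathcal X,p}$, with residue field $\kappa$. Then $\widehat{\mathcal O}/(t)\cong\kappa[[x,y]]/(xy)$, with $V$ given by $x=0$. In particular, $V$ is regular at $p$.

The ring $\widehat{\mathcal O}$ is a normal domain of dimension $r+1$, whose maximal ideal is generated by $x,y,t_1,\dots,t_r$. It is therefore a hypersurface. The formal Morse lemma with parameters gives
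$$\widehat{\mathcal O}\cong\kappa[[x,y,t_1,\dots,t_r]]/(xy-g(t)),\qquad g(0)=0,\quad g\ne0.$$
Let $\gamma$ be the $a$-weighted order of $g$. Then $\gamma\ge\min a_i$.

**Step 2: a path of lc places.** For $0<s<\gamma$, give $x,y,t_i$ the weights $\gamma-s,\ s,\ a_i$. The induced filtration of $\widehat{\mathcal O}$ has associated graded ring $\kappa[x,y,t]/(xy-\operatorname{in}_ag)$. This is a domain, so the filtration defines a valuation $\nu_s$ centred at $p$.

Every $F\in\widehat{\mathcal O}$ has an expansion $\sum c_{mij}t^mx^iy^j$ in monomials with $ij=0$. These monomials form a basis of the graded ring. Hence
$$\nu_s(F)=\min_{c_{mij}\ne0}\big\{\langle a,m\rangle+i(\gamma-s)+js\big\}.\tag{4.2}$$
By Dickson's lemma, finitely many terms suffice for all $s$. So, for $F\neq 0$, the function $s\mapsto\nu_s(F)$ extends to $[0,\gamma]$. It is nonnegative, concave and piecewise linear, with integer slopes.

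The limit $\nu_0$ is a valuation, and $\nu_0(F)=0$ exactly when $F|_V\ne0$. Since $\nu_0(t_i)=a_i$, fact (P5) gives $\nu_0=[v,a]$ on $k(\mathcal X)$.

For $0<s<\gamma$, the valuation $\nu_s$ is an lc place of $(\mathcal X,\mathcal H)$. This property is unaffected by completion, as one sees by pulling back a log resolution. So we may check it on the hypersurface $\kappa[[t]][x,y]/(xy-g)$. Its log canonical sheaf is generated by
$$\frac{dy}{y}\wedge\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_r}{t_r}.$$
Under the birational projection to $\operatorname{Spec}\kappa[[t]][y]$, the valuation $\nu_s$ is monomial in $y,t_1,\dots,t_r$. Its log discrepancy is therefore zero.

By Lemma 3.2, $\nu_s=[w_s,a]$ with $w_s\in\mathrm{LC}$ and $A(w_s)=A(v)$. By (4.2) and (P3), the coordinates of $w_s$ are piecewise linear in $s$ with integer slopes. Thus, for small $s$,
$$w_s=v+s\xi,\qquad \xi\in T_v\cap\mathbb Z^J,\qquad A(\xi)=0.$$

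**Step 3: the bound.** The function $\nu_s(\tilde f)=w_s(f)-\langle a,\mathbf e(f)\rangle$ is concave and nonnegative up to $s=\gamma$. Hence
$$0\le v(f)-\langle a,\mathbf e(f)\rangle+\gamma\,\partial_\xi f.$$
This proves (4.1).

**Step 4: $\xi\notin C_v$.** Suppose $\xi\in C_v$. Write $\partial F$ for the right derivative of $\nu_s(F)$ at $0$. Since $\nu_s=[w_s,a]$, we have $\partial F\ge0$ for all nonzero $F\in\mathcal R$. The same holds for nonzero $F\in\mathcal O$, because units have value zero for every $s$.

By the independence of the $a_i$, any nonzero $F\in\mathcal O$ can be written as
$$F=t^mb+F',\qquad m\in\mathbb N^r,\quad b\in\mathcal O_{\mathcal X,V}^\times,\quad\nu_0(F')>\nu_0(F).$$
Then $\partial F=\partial b=\operatorname{ord}_p(b|_V)$. For the last equality, write $b$ as a quotient of two elements of $\mathcal O$ that do not vanish on $V$, and use (4.2). It follows that $b|_V$ is regular at $p$. So we can choose $b\in\mathcal O$.

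Take $G\in\mathcal O$ whose image generates the ideal of $V$ in $\mathcal O/(t)$. Then $\nu_0(G)>0$, so its leading exponent $m$ is nonzero. Subtracting $t^mb$ increases $\nu_0(G)$ without changing $G$ modulo $(t)$. The values lie in the discrete set $\langle a,\mathbb N^r\rangle$. After finitely many subtractions, we reach $\nu_0(G)>\gamma$.

However, the monomial $x$ occurs in the expansion of $G$, since it occurs modulo $(t)$. So (4.2) gives $\nu_0(G)\le\gamma$, a contradiction. ∎

## 5. Proof of the criterion

### Proof of Theorem A

**(1)⇒(2).** Suppose the initial forms of $f_1,\dots,f_l$ generate $\operatorname{gr}_vR$. Any $f\neq 0$ is a linear combination of monomials in the $f_j$ of value $v(f)$, plus an element of larger value. So $\partial_\xi f\ge0$ whenever all $\partial_\xi f_j\ge0$. Thus $C_v$ is cut out in $T_v$ by finitely many rational piecewise linear inequalities.

**(2)⇒(3).** Define each of the finitely many cones by integral linear inequalities. An integral vector outside such a cone violates one of its inequalities by at least $1$. Adding $\varepsilon v$ cannot repair this when $\varepsilon$ is small, independently of the vector.

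**(3)⇒(1).** Let $r=\dim N_v$. We prove the following statement, which implies (1) by Lemma 3.3.

> (∗) There are $e_1,\dots,e_r$ as in §3 such that $X_0$ is irreducible and $v=u_{X_0}(a)$ for some $a\in\mathbb R^r_{>0}$.

If $r=1$, write $v=a\operatorname{ord}_E$. Then $\mathcal O(X_0)=\operatorname{gr}_ER$ is a domain, and (∗) holds. Assume $r\ge2$, and put $\varepsilon'=\varepsilon/(2r)$.

*Choice of divisors.* Since $v$ is quasi-monomial, $\operatorname{gr}_vR$ has transcendence degree $n$. Fix $f_1,\dots,f_n\in R$ with algebraically independent initial forms.

Write $N_v=\mathbb Rv\oplus N'$. Choose a small full-dimensional simplex in $N'$ with barycentre $0$. By Kronecker's theorem, every tail of the ray $\mathbb R_{>0}v$ is dense in $N_v/(N_v\cap\mathbb Z^J)$. So there are integral vectors
$$z_i=q_iv+\delta_i\qquad(1\le i\le r),$$
with $q_i$ arbitrarily large and with $\delta_i\in N'$ arbitrarily close to the vertices of the simplex. We can therefore arrange the following.

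* $\delta_i\ge-\varepsilon'v$ coordinatewise.
* $\sum c_i\delta_i=0$ for some $c_i\in[1,2]$.
* The $z_i$ lie in the same open face of $\mathrm{LC}$ as $v$.
* Each function $w(f_j)$ is linear on the cone spanned by the $z_i$.

Put $b_i=c_i/\sum_jc_jq_j$. Then $v=\sum b_iz_i$ and $\sum b_iq_i=1$. Write $z_i=d_ie_i$ with $e_i$ primitive, and put $a_i=d_ib_i\ge b_i$. By the minimality of $N_v$, the $e_i$ form a basis of $N_v$, and the $a_i$ are $\mathbb Q$-linearly independent.

By (P1), $z_i(f)\ge(q_i-\varepsilon')v(f)$. Together with concavity, this gives
$$0\le v(f)-\langle a,\mathbf e(f)\rangle\le\varepsilon'v(f)\sum_i b_i\le\varepsilon\,v(f)\min_i a_i.\tag{5.1}$$

*The component determined by $v$.* By (5.1), $[v,a]$ has a centre $V\subset X_0$. We have $v(f_j)=\langle a,\mathbf e(f_j)\rangle$, and the initial forms of the $f_j$ are algebraically independent. So every nonzero polynomial in $\tilde f_1,\dots,\tilde f_n$ has $[v,a]$-value zero. Hence $\dim V\ge n$, and $V$ is a component of $X_0$. By (P5), $v=u_V(a)$.

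*Irreducibility.* Suppose $X_0$ is reducible. Proposition 4.1 and (5.1) give an integral $\xi\notin C_v$ with $A(\xi)=0$ and $\partial_\xi f\ge-\varepsilon v(f)$ for all $f$. By (2.1), $\xi+\varepsilon v\in C_v$. This contradicts (3). ∎

### Proof of Corollary B

The implications (1)⇒(2)⇒(3) are clear. For generic $v$, we have $T_v=\mathbb R^r$ and $\partial_\xi f=\langle\xi,\operatorname{wt}(f)\rangle$. So $C_v$ is the dual of the cone in (3), and Theorem A gives (3)⇒(1). ∎

### Proof of Corollary C

Let $X=\operatorname{Spec}R$, and let $\Delta$ and $D$ be the cones over $\bar\Delta$ and the complement. They satisfy our standing assumptions [Kol13, §3.1]. The cone of lc places on $X$ is the product of the one on $\bar X$ with $\mathbb R_{\ge0}$.

Choose $b>0$ outside the rational span of the value group of $v$, and put
$$v_b\Big(\sum f_m\Big)=\min_m\big(v(f_m)+bm\big).$$
Then $\operatorname{gr}_{v_b}R\cong\operatorname{gr}_vR$ and
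$$C_{v_b}=\{(\xi,c)\in T_v\times\mathbb R: c\ge-\lambda_v(\xi)\}.$$
Here $\lambda_v$ is finite because $v(f)/m$ is bounded. The first assertion now follows from Theorem A.

If $v$ is generic, so is $v_b$. Its closed weight cone is the cone over the Newton–Okounkov body, so Corollary B applies. ∎

**Corollary 5.1.** *If $A>0$ on $C_v\setminus0$, then $\operatorname{gr}_vR$ is finitely generated.*

*Proof.* By compactness, $A\ge c\|\cdot\|$ on $C_v$ for some $c>0$. If $A(\xi)=0$ and $\xi+\varepsilon v\in C_v$, then $\|\xi\|\le\varepsilon(A(v)/c+\|v\|)$. For small $\varepsilon$, the only such integral vector is $0$. ∎

**Remark 5.2.** Genericity cannot be dropped from (2)⇒(1) in Corollary B. Take an lc place $v$ with $\operatorname{gr}_vR$ not finitely generated, and let $a=(a_1,\dots,a_d)$ list its nonzero coordinates. The lc place $[v,a]$ on $X\times\mathbb A^d$ has value semigroup $\sum\mathbb Na_i$. Its graded ring is a polynomial ring over $\operatorname{gr}_vR$, so it is not finitely generated.

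## 6. The neighbourhood of a Kollár valuation

Theorem D is trivial for curves, so assume $n\ge2$ from now on.

We use the following known property of a Kollár valuation $v$ [Che24, Lemma 3.8]. For each $0\ne f\in R$, there are $\varepsilon>0$ and a $\mathbb Q$-complement $D_f\ge\varepsilon\operatorname{div}(f)$, defined near $o$, that has $v$ as an lc place.

**Lemma 6.1.** *Let $v\in\mathrm{LC}$ be Kollár.*

1. *$v$ satisfies the conditions of Theorem A, and hence (∗).*
2. *If $w\in\mathrm{LC}$ satisfies $w\ge v$ on $R$ and $A(w)\le A(v)$, then $w=v$.*

The finite generation in (1) is due to [XZ25]. For (2), compare [Liu26, Theorem 1.3].

*Proof.* (1) Let $\xi\in C_v$. The inequality $A(v+s\xi)\ge(v+s\xi)(D_f)$ is an equality at $s=0$. Differentiating gives $A(\xi)\ge\varepsilon\partial_\xi f\ge0$. If $A(\xi)=0$, then $\partial_\xi f=0$ for every $f$, so $\xi=0$ by (P3). Now apply Corollary 5.1.

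(2) We have $A(w)\ge w(D_f)\ge v(D_f)=A(v)\ge A(w)$. Equality throughout forces $w(f)=v(f)$, and $f$ was arbitrary. ∎

The next lemma is a standard construction of models.

**Lemma 6.2.** *Let $\mathcal F\subset R\setminus0$ be finite, let $c_g\in\mathbb Q_{>0}$ for $g\in\mathcal F$, and put*
$$\Omega=\{w\in\mathrm{LC}:w(g)\ge c_gA(w)\text{ for all }g\in\mathcal F\}.$$
*Assume that the nonzero points of $\Omega$ are centred at $o$. Cut $\Omega$ into cones by the faces of $\mathrm{LC}$ and by any finite set of rational hyperplanes. Then there exist:*

* *a simplicial refinement $\mathcal T$ with the same rays, generated by $e_i=\operatorname{ord}_{E_i}$;*
* *a $\mathbb Q$-complement $D'$ whose set of lc places is $\Omega$;*
* *a projective birational morphism $W\to X$, with $W$ $\mathbb Q$-factorial and of Fano type over $X$, whose exceptional divisors are exactly the $E_i$.*

*They can be chosen to satisfy:*

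1. *at the centre of each $w\in\Omega$, the pair $(W,\sum E_i)$ is toroidal, and its cone is the smallest cone of $\mathcal T$ containing $w$;*
2. *$H_W=-\sum A(e_i)E_i$ is semiample over $X$.*

*Proof.* For sufficiently divisible $d\ge2$, put
$$\mathfrak c=\mathcal O_X(-dD)+(g^{d/c_g}:g\in\mathcal F).$$
The pair $(X,\Delta+\mathfrak c^{1/d})$ is lc, and its set of lc places is $\Omega$. Let $D'$ be $1/d$ times the divisor of a general member of $\mathfrak c$.

Subdivide $\mathrm{LC}$ by the function $\min\{0,\ \min_g(w(g)-c_gA(w))\}$, which is concave on each face. Next cut by the given hyperplanes. Finally, perform star subdivisions at the existing rays to obtain a simplicial fan. These subdivisions are projective. They define a $\mathbb Q$-factorial toroidal modification $Y'\to Y$ and a subfan $\mathcal T$ with support $\Omega$.

Take the crepant pullback to $Y'$ of $\Delta+(1-\varepsilon)D$, for small $\varepsilon>0$. Raise the coefficients of all exceptional divisors other than the $E_i$ to numbers just below $1$. This gives a klt pair whose log canonical divisor is numerically equivalent over $X$ to an effective divisor supported on exactly those other exceptional divisors.

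An MMP over $X$ contracts exactly these divisors and is an isomorphism outside them. None of them contains the centre of a valuation in $\Omega$. So we obtain a model $W$, of Fano type over $X$, satisfying (1).

The strict transform of $D'$ is numerically equivalent to $H_W$ over $X$. It contains no centre of a valuation in $\Omega$, since these centres are already lc centres of $(W,\sum E_i)$. So an $H_W$-MMP preserves (1), and it ends with (2). ∎

We call the closures of the centres of the valuations in $\Omega\setminus 0$ the *strata* of $W$. They are the lc centres of the crepant pullback of $(X,\Delta+D')$. An intersection of lc centres is a union of lc centres [Fuj11, Theorem 9.1]. So every intersection of some of the $E_i$ is a union of strata.

The point of the next proposition is that the neighbourhood does not depend on $f$.

**Proposition 6.3.** *Let $v\in\mathrm{LC}$ be Kollár. There is an open convex cone $U_v\subset\mathbb R^J$ containing $v$ with the following properties. First, $U_v\cap\mathrm{LC}=U_v\cap T_v$. Second, for every primitive integral $e\in U_v\cap N_v$ and every $0\ne f\in R$, there are $0\ne h\in R$, $d>0$ and $c\in\mathbb Q$ such that*
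$$w(h)=d\big(\partial^e_wf+cA(w)\big)\qquad\text{for all }w\in U_v\cap\mathrm{LC}.$$

*Proof.* **Step 1: a star-shaped neighbourhood.** By Lemmas 6.1 and 3.3(2), there is a finite set $\mathcal F$ such that $v$ is the only $w\in\mathrm{LC}$ with $A(w)\le A(v)$ and $w\ge v$ on $\mathcal F$. We may assume $v(g)>0$ for all $g\in\mathcal F$.

Choose an open convex cone $U\ni v$ on which the nonzero coordinates of $v$ stay positive. Take it so small that $U\cap\mathrm{LC}=U\cap T_v$ and $w(g)=\partial^v_wg$ on this set, for all $g\in\mathcal F$. By compactness, there is a rational $\eta\in(0,1/2)$ such that
$$\Big\{w\in\mathrm{LC}\setminus0:\ \frac{w(g)}{A(w)}\ge(1-2\eta)\frac{v(g)}{A(v)}\text{ for all }g\in\mathcal F\Big\}\subset U.$$
Choose $U_v\subset U$ so small that, on $U_v\cap\mathrm{LC}$, each $w(g)/A(w)$ is within a factor $1\pm\eta/2$ of $v(g)/A(v)$.

Now fix $e=\operatorname{ord}_E\in U_v\cap N_v$. Put
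$$\chi(w)=\min_{g\in\mathcal F}\frac{w(g)}{e(g)}-(1-\eta)\frac{A(w)}{A(e)},\qquad\Omega=\{w\in\mathrm{LC}:\chi(w)\ge0\}.$$
Our choices give $U_v\cap\mathrm{LC}\subset\Omega\subset U\cup\{0\}$.

By (2.1), $T_e=T_v$, and $w(g)=\partial^e_wg$ on $U\cap\mathrm{LC}$ for $g\in\mathcal F$. So on this set $\chi$ agrees with a rational piecewise linear function $\chi'$ on $T_e$ satisfying
$$\chi'(w+se)=\chi'(w)+s\eta\qquad(s\in\mathbb R).$$
The set $\{\chi'\ge0\}\setminus0$ is star-shaped about $e$, and hence connected. Its intersection with $U$ is $\Omega\setminus0$, which is both open and closed in it. Therefore $\Omega=\{\chi'\ge0\}$.

Put $\psi(w)=\partial^e_wf$. Choose rational hyperplanes through $e$ that cut $T_e$ into cones $K$ on which $\chi'$ and $\psi$ are linear. Each $K$ contains $\mathbb Re$, so
$$K\cap\Omega=\mathbb R_{\ge0}e+\big(K\cap\{\chi'=0\}\big).$$
Apply Lemma 6.2 with these hyperplanes. Every maximal cone of $\mathcal T$ then has $e$ as a ray, and $\chi$ vanishes on all other rays.

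For a rational function $\varphi$ on $\Omega$ that is linear on the cones of $\mathcal T$, write $[\varphi]=\sum\varphi(e_i)E_i$. By Lemma 6.2(1), $w([\varphi])=\varphi(w)$ on $\Omega$. We have $[\chi]=\eta E$ and $[A]=-H_W$.

**Step 2: an MMP that avoids the strata.** Let $W\to X'$ be the ample model of $H_W$ over $X$. Run an MMP over $X'$ for $L=-[\psi]$. We claim that every step is an isomorphism at the generic points of all strata. In particular, every step preserves Lemma 6.2(1).

Suppose not, and let $W$ denote the model just before the first step that fails. The exceptional locus of that step contains a stratum. Since every maximal cone contains $e$, it contains a stratum $Z\subset E$. Take a general point $z\in Z$ and a contracted curve $C$ through $z$. Then
$$L\cdot C<0,\qquad H_W\cdot C=0.$$

*The curve $C$ lies in $E$.* Take $w\in\Omega$ with centre $Z$, and choose $g\in\mathcal F$ attaining the minimum in $\chi(w)$. The divisor
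$$G=\frac{\operatorname{div}_W(g)}{e(g)}-\eta E-\frac{1-\eta}{A(e)}[A]$$
is effective, and $w(G)=0$. So $z\notin\operatorname{Supp}G$, and
$$0\le G\cdot C=-\eta\,E\cdot C.$$
Since $C$ meets $E$ at $z$, it follows that $C\subset E$.

*The restriction of $L$ to $E$ has an effective representative missing $z$.* The divisor $G'=\operatorname{div}_W(f)+L$ has coefficient zero along $E$. So it can be pulled back to the normalization $E^\nu$.

Consider the generic point of any stratum contained in $E$. After completion and a finite toric cover, we have coordinates $y_0,\dots,y_l$ with $E$ given by $y_0=0$. Write
$$f=y_0^m\big(f_0(y_1,\dots,y_l)+y_0f_1\big),\qquad f_0\ne0.$$
On the corresponding cone, $\psi(w)=w(y_0^mf_0)$. This function is linear, so $f_0$ is a monomial times a unit. Hence $G'|_{E^\nu}$ is zero near that generic point.

This applies to $Z$ and to every component of $E\cap E_i$ with $E_i\ne E$. Away from those $E_i$, the divisor $G'$ is effective. So $G'|_{E^\nu}$ is effective and misses the points over $z$. Intersecting it with a curve in $E^\nu$ that maps onto $C$ gives $L\cdot C\ge0$. This contradiction proves the claim.

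**Step 3: conclusion.** On the final model, $L$ is semiample over $X'$. So $L+cH_W=-[\psi+cA]$ is semiample over $X$ for $c\gg0$.

For sufficiently divisible $d$, a general section of $d(L+cH_W)$ is a rational function $h$ such that $\operatorname{div}_W(h)-d[\psi+cA]$ is effective and contains no stratum. Since the $E_i$ are exceptional, $h\in R$. Thus $w(h)=d(\psi(w)+cA(w))$ on $\Omega$. ∎

Let $\sigma\subset\mathrm{LC}$ be a rational simplicial cone whose primitive generators $e_1,\dots,e_r$ are centred at $o$. Call $\sigma$ *split* if the associated $X_0$ is irreducible and $u_{X_0}(a)=\sum a_ie_i$ for all $a\ge0$. Rays are split.

**Proposition 6.4.** *Let $v$ and $U_v$ be as above. Let $\sigma'\subset U_v\cup\{0\}$ be split, and let $e_0\in U_v\cap N_v$ be a primitive integral vector outside the span of $\sigma'$. Then $\sigma=\mathbb R_{\ge0}e_0+\sigma'$ is split.*

*Proof.* We have $\sigma\subset \mathrm{LC}$, because $T_v+N_v=T_v$ and $U_v$ is convex. Let $e_1,\dots,e_r$ generate $\sigma'$. Let $\mathcal R',X_0'$ be the objects of §3 for $\sigma'$, and $\mathcal R,X_0$ those for $\sigma$.

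Let $V$ be any component of $X_0$. Choose $a'\in\mathbb R_{>0}^r$ with $\mathbb Q$-linearly independent entries, and put
$$w'=\sum_{i\ge1}a_i'e_i,\qquad u_s=u_V(1-s,sa')\quad(0\le s\le1).$$

We first identify the endpoints of this path. Since $\mathcal R[t_0^{-1}]=\mathcal R'[t_0^{\pm1}]$, the monomial valuation of weight $(0,a')$ at $V$ is centred at the generic point of $X_0'\times\mathbb G_m$. As $\sigma'$ is split, (P5) gives $u_1=w'$. In the same way, $u_0=e_0$.

By (P3), $u_s=e_0+s\zeta$ for small $s$. Put $\theta=w'-e_0$. By (3.1), $A(\zeta)=A(\theta)$. All derivatives below are taken at $e_0$.

Given $f\ne0$, choose $h$ by Proposition 6.3 with $e=e_0$. The function $u_s(h)$ is concave in $s$, while $w(h)$ is affine on the segment $[e_0,w']$. Therefore
$$\partial_\zeta h\ge w'(h)-e_0(h)=\partial_\theta h.$$
Since $A(\zeta)=A(\theta)$, the formula for $w(h)$ gives
$$\partial_\zeta f\ge\partial_\theta f.\tag{6.1}$$

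Now suppose $\tilde f|_V\ne0$. By concavity, (6.1) and (3.1),
$$(e_0+s\theta)(f)\le e_0(f)+s\,\partial_\zeta f=(1-s)e_0(f)+s\sum_{i\ge1}a_i'e_i(f).$$
The concave function $w(f)$ on $\sigma$ is at least the linear interpolation of its values on the generators. We have just shown that equality holds at an interior point. Hence $w(f)$ is linear on $\sigma$.

Take $a\in\mathbb R^{r+1}_{>0}$ with $\mathbb Q$-linearly independent entries. The valuation $[\sum a_ie_i,a]$ is nonnegative on $\mathcal R$, and its centre is a homogeneous prime containing all $t_i$. By the linearity just proved, this prime contains no homogeneous element that is nonzero on $V$. So it is the ideal of $V$.

Since $V$ was arbitrary, $X_0$ is irreducible. By (P5), $u_{X_0}(a)=\sum a_ie_i$ for these $a$, and by continuity for all $a\geq 0$. ∎

## 7. Proof of the finiteness conjecture

**Lemma 7.1.** *For $P$ as in Theorem D, the set $P\setminus0$ is a finite union of relative interiors of split cones.*

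*Proof.* We may assume $P$ is convex. We use induction on $d=\dim P$; the case $d\le1$ is clear. It suffices to write $P$ as a finite union of closed split cones, since the induction hypothesis then handles their proper faces. By compactness, it suffices to cover a neighbourhood in $P$ of each $v\in P\setminus0$ by finitely many split cones contained in $P$.

Put $r=\dim N_v$. The tangent cone of $P$ at $v$ is rational, so its lineality space contains $N_v$. Write this tangent cone as a finite union of cones
$$N_v\oplus\operatorname{cone}(p_1,\dots,p_{d-r}),$$
where the $p_i$ are rational and linearly independent modulo $N_v$.

Choose a small rational simplicial cone $\sigma_v\subset P\cap(U_v\cup\{0\})$ that spans $N_v$ and has $v$ in its relative interior. Choose a rational point $e_*$ in that relative interior. For small rational $s>0$, the cones
$$P'=\operatorname{cone}(e_*+sp_1,\dots,e_*+sp_{d-r})$$
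lie in $P\cap(U_v\cup\{0\})$. The cones $\sigma_v+P'$ cover a neighbourhood of $v$ in $P$, because
$$z+\sum\lambda_ip_i=\Big(z-\frac{\sum\lambda_i}{s}e_*\Big)+\sum\frac{\lambda_i}{s}(e_*+sp_i),$$
and the first term lies in $\sigma_v$ when $z\in N_v$ is near $v$ and the $\lambda_i\geq 0$ are small.

Since $\dim P'<d$, each $P'$ is a finite union of split cones $\sigma'$. Add the generators of $\sigma_v$ one at a time. Proposition 6.4 shows that each $\sigma_v+\sigma'$ is split. If $d=r$, start instead from a ray of $\sigma_v$. ∎

**Lemma 7.2.** *Let $\sigma\subset\mathrm{LC}$ be a nonzero rational simplicial cone whose nonzero points are centred at $o$. Let $f_1,\dots,f_l\in R\setminus0$ be such that each $w(f_j)$ is linear on $\sigma$. Assume that, for $v\in\sigma\setminus0$ and $w\in\mathrm{LC}$,*
$$A(w)\le A(v)\ \text{ and }\ w(f_j)\ge v(f_j)\text{ for all }j\quad\Longrightarrow\quad w=v.\tag{7.1}$$
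*Then $\sigma$ is the cone of a Kollár model.*

*Proof.* Let $e_1,\dots,e_r$ be the primitive generators of $\sigma$. Put $m_j=\mathbf e(f_j)$ and $\alpha=(A(e_i))_i$.

*The vector $\alpha$ is an interior point of $\operatorname{cone}(m_1,\dots,m_l)\subset\mathbb R^r$.* Otherwise there is $b\ne0$ with $\langle b,m_j\rangle\ge0\ge\langle b,\alpha\rangle$ for all $j$. For $v$ in the relative interior of $\sigma$ and small $s>0$, the valuation $w=v+s\sum b_ie_i$ would violate (7.1).

*The cone $\sigma$ has the form considered in Lemma 6.2.* Linear programming duality gives
$$\begin{aligned}\mu(w)&:=\min\Big\{\sum c_jw(f_j):c\ge0,\ \sum c_jm_j\ge\alpha\Big\}\\&\phantom{:}=\max\big\{\langle a,\alpha\rangle:a\ge0,\ \langle a,m_j\rangle\le w(f_j)\text{ for all }j\big\}.\end{aligned}$$
The second expression and (7.1) show that $\{w\in\mathrm{LC}:\mu(w)\ge A(w)\}=\sigma$. The first is a minimum over the finitely many vertices of a rational polyhedron. So $\sigma$ is cut out by finitely many inequalities $w(g)\ge c_gA(w)$, where each $g$ is a monomial in the $f_j$.

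Apply Lemma 6.2 without extra hyperplanes. Then $\mathcal T$ consists of the faces of $\sigma$, and the strata of $W$ are the irreducible sets $Z_I=\bigcap_{i\in I}E_i$. Let $\rho\colon W\to W'$ be the ample model of $H_W$. Put $E=\sum E_i$ and $E'=\rho_*E$, and let $\Delta_W$, $\Delta_{W'}$ be the strict transforms of $\Delta$. Since
$$-(K_W+\Delta_W+E)\sim_{\mathbb Q,X}H_W,$$
the pair $(W',\Delta_{W'}+E')$ is crepant to $(W,\Delta_W+E)$. It is lc, its set of lc places is $\sigma$, and $-(K_{W'}+\Delta_{W'}+E')$ is ample over $X$.

*This pair is qdlt.* By the linearity of $w(f_j)$, the strict transform $G_j\subset W$ of $\operatorname{div}(f_j)$ contains no stratum. Write $\alpha=\sum c_jm_j$ with all $c_j\in\mathbb Q_{>0}$. Then $\sum c_jG_j\sim_{\mathbb Q}H_W$ is pulled back from $W'$. So the complement of its support is $\rho^{-1}(W^\circ)$ for an open set $W^\circ\subset W'$ meeting every $\rho(Z_I)$.

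Since the $m_j$ span $\mathbb R^r$, a multiple of each $E_i$ is the divisor of a Laurent monomial in the $f_j$ on $\rho^{-1}(W^\circ)$. Thus $E_i'=\rho_*E_i$ is a prime divisor, it is $\mathbb Q$-Cartier on $W^\circ$, and $E_i=\rho^*E_i'$ there.

On $W^\circ$ we therefore have $\rho(Z_I)=\bigcap_{i\in I}E_i'$. This has codimension at most $|I|$, and hence exactly $|I|$. So each lc centre of codimension $|I|$ lies on $|I|$ reduced boundary components that are $\mathbb Q$-Cartier at its generic point. This is the qdlt condition [dFKX17, Proposition 34 and Definition 35].

Finally, $-\sum\alpha_iE_i'$ is ample over $X$, so the exceptional locus of $W'\to X$ is $E'$. Hence $W'$ is a Kollár model with $\mathrm{QM}(W',E')=\sigma$. ∎

### Proof of Theorem D

By Lemma 7.1, $P\setminus0$ is the union of the relative interiors of finitely many split cones. By Lemma 3.3(1), the isomorphism class of $\operatorname{gr}_vR$ is constant on each of them.

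Let $\mathcal F$ be the union of the finite sets that Lemma 3.3(2) provides for these cones. By Lemma 6.1(2), $\mathcal F$ satisfies (7.1) for every $v\in P\setminus0$.

Choose a finite rational simplicial fan with support $P$ such that $w(f)$ is linear on each cone, for every $f\in\mathcal F$. Lemma 7.2 applies to every nonzero cone of this fan. ∎

Taking $P=\mathrm{LC}$ gives [LX24, Conjecture 1.8(2)]. Taking $P$ to be the cone over a closed cell of the dual complex gives part (2′).
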